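\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\renewcommand{\thethm}{\thesection.\Alph{thm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{exs}{Examples}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
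\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spz}{sp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Zero-cycles in smooth families of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth families of Fano manifolds over the projective line,
defined over an arbitrary field of characteristic zero. We prove that
the inclusion of a fiber into the total space is an isomorphism on
integral Chow groups of zero-cycles, over every extension of the ground
field. It follows that a smooth Fano family over a stably rational
complex projective manifold of any dimension has multisections of
coprime degrees. We also show that parallel transport is induced by an
integral algebraic cycle. The proofs combine the Seidel representation
with an integrality theorem for the virtual class of the space of
sections.
\end{abstract}

\maketitle

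\section{Introduction and summary of the main results}\label{s:intro}

The subject of this paper is a class of algebraic fibrations which we
call \emph{smooth Fano families}. Let $k$ be a field of characteristic
zero. A smooth Fano family over a $k$-variety $B$ is a smooth projective
morphism $\pi:X\to B$ whose geometric fibers are connected and have
ample anticanonical bundle. We write $X_b$ for the fiber over $b$.

Having no singular fibers over a complete rational base is a strong
condition. The theory of the Seidel representation~\cite{Se,LMP,Mc}
implies that every smooth projective morphism to $\PP^1_{\CC}$ has a
section, and Pieloch~\cite{Pi} showed that one singular fiber may be
allowed. Biran and Jerby~\cite{BJ} applied the same theory to pencils
without singular members and obtained restrictions on the topology of
the fibers. Abouzaid, McLean and Smith~\cite{AMS} proved that the
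integral cohomology of a smooth family over $\PP^1_\CC$ splits
additively (see also~\cite{BX}). Bai, Pomerleano and Xu~\cite{BPX}
extended the splitting, with any field of coefficients, to stably
rational bases.

These results do not say whether sections persist when the base has
higher dimension, or when the ground field is not algebraically closed.
This leaves two questions.
\begin{enumerate}
\item Let $X\to\PP^1_k$ be smooth and projective. If one fiber has a
$k$-point, does every fiber over a $k$-point have one?
\item Does a smooth projective morphism to $\PP^r_\CC$ have a rational
section?
\end{enumerate}
For families of flag varieties both answers are positive, by the theorem
of Raghunathan and Ramanathan on torsors over the line~\cite{RR}. The
theorem of Graber, Harris and Starr~\cite{GHS} covers all Fano fibers,
but only over curves defined over an algebraically closed field. Its
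extension to surfaces~\cite{dJHS} needs much stronger hypotheses on the
fibers. Here we settle both questions for all smooth Fano families, in
the form where points are replaced by zero-cycles of degree one.

We denote by $\CH_*$ Chow groups with \emph{integer} coefficients. Recall
that the \emph{index} of a projective variety is the greatest common
divisor of the degrees of its closed points, and that $V$ is
\emph{universally $\CH_0$-trivial} if $\deg:\CH_0(V_L)\to\ZZ$ is an
isomorphism for every field extension $L$. Our main result is:

\begin{mainthm}\label{mt:ch0}
Let $X\to\PP^1_k$ be a smooth Fano family and let $t\in\PP^1(k)$. For
every field extension $L/k$ the inclusion of the fiber induces an
isomorphism
$$\CH_0\bigl((X_t)_L\bigr)\longrightarrow\CH_0(X_L).$$
In particular all the fibers over $k$-points have the same index. If one
of them is universally $\CH_0$-trivial, then so are all the others, and
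so is $X$.
\end{mainthm}

Applying Theorem~\ref{mt:ch0} over the function field of the base we
obtain:

\begin{maincor}\label{mc:index}
Let $k$ be algebraically closed. Let $B$ be either a stably rational
smooth projective variety, or the complement in $\PP^r$ of a closed
subset of codimension at least $2$. Then the generic fiber of every
smooth Fano family over $B$ has a zero-cycle of degree one.
\end{maincor}

In other words, the degrees of the rational multisections have no common
factor. There is no restriction on the dimension of $B$, or on the
dimension, Picard number or Fano index of the fibers.

The method also gives information on cycles of every dimension. For a
complex variety $V$ put $H(V)=H^*(V;\ZZ)/\mathrm{torsion}$.

\begin{mainthm}\label{mt:transport}
Let $k\subset\CC$, let $X\to\PP^1_k$ be a smooth Fano family of relative
dimension $n$, and let $s,t\in\PP^1(k)$. Then parallel transport
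$H(X_{s,\CC})\to H(X_{t,\CC})$ is induced by an element of
$\CH_n(X_s\times X_t)$.
\end{mainthm}

Thus the lattice of classes of integral algebraic cycles is the same in
all fibers. The integral Hodge conjecture, modulo torsion, holds in a
given degree for one fiber if and only if it holds for all of them. (For
curve classes, see the recent preprint~\cite{IHC}.)

\begin{exs}
\begin{enumerate}
\item Smooth Fano families over $\PP^1$ need not be isotrivial, even when
the fibers have Picard number one. Kuznetsov~\cite[\S1.2]{Ku} found such
families among the six-dimensional linear sections of the spinor
tenfold. See~\cite{IKTT} for their arithmetic.
\item Singular fibers in codimension one cannot be allowed in
Corollary~\ref{mc:index}. The conic $x^2=ay^2+bz^2$ over $\CC(a,b)$ has
index $2$.
\item ``Stably rational'' cannot be weakened to ``unirational''. A
nonzero Brauer class on the Artin--Mumford threefold~\cite{AM} gives a
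smooth family of projective spaces whose generic fiber has even index.
\item Universal $\CH_0$-triviality is not constant in smooth Fano
families over arbitrary connected bases, by the examples of Hassett,
Pirutka and Tschinkel~\cite{HPT}.
\end{enumerate}
\end{exs}

The proofs rest on the fact that the count of sections of a family over
$\PP^1$ is an operator $\Psi$ on $H(X_t)$ which is invertible \emph{over
$\ZZ$}. The identity is therefore an integral combination of positive
powers of $\Psi$, and $\Psi^j$ counts the sections of a base change of
degree $j$. To turn these counts into cycles over $k$ we must use the
algebraic moduli stack of sections. This stack is usually obstructed and
has nontrivial stabilizers, so its virtual class is a priori only a
rational cycle. An integer degree is of no help here, since half a point
of degree two also has degree one. What is needed is the following
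(see~\S\ref{s:fano-ham} for the notation).

\begin{mainthm}\label{mt:integral}
Let $Y\to\PP^1_L$ be a smooth Fano family over a field $L$ of
characteristic zero. Let $\cM_d(Y)$ be the stack of two-pointed stable
sections of vertical degree $d$, and $M_d(Y)$ its coarse moduli space.
Then the push-forward of $[\cM_d(Y)]^{\vir}$ lies in the image of
$\CH_*(M_d(Y))\to\CH_*(M_d(Y))_\QQ$.
\end{mainthm}

The idea of extracting integral classes from an orbifold by
single-valued perturbations is due to Fukaya and Ono~\cite{FO}. It was
carried out in the symplectic category by Bai and Xu~\cite{BX}. Our
perturbations are algebraic and defined over $L$, and the Fano condition
ensures that their zero loci have generically trivial stabilizers.

We stress that we obtain zero-cycles and not rational points, and that
the proof uses the Fano hypothesis. Questions (1) and (2) remain open in
their literal form; see~\S\ref{s:discussion}.

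\subsubsection*{Organization of the paper}
Two lemmas on zero-cycles are collected in~\S\ref{s:zero}, and the facts
we need about the Seidel representation in~\S\ref{s:seidel}.
In~\S\ref{s:fano-ham} we express this representation through algebraic
moduli spaces. Theorem~\ref{mt:integral} is proved
in~\S\ref{s:integral}, and the other main results in~\S\ref{s:proofs}.
We end in~\S\ref{s:discussion} with some questions.

\section{Basic facts on zero-cycles}\label{s:zero}

Our reference for intersection theory is~\cite{Fu}. Let $V,W$ be smooth,
projective and geometrically integral over $k$. A class
$\Gamma\in\CH_{\dim V}(V\times W)$ induces maps
$\Gamma_*:\CH_0(V_L)\to\CH_0(W_L)$ for all $L/k$. We call its restriction
to $\CH_0(W_{k(V)})$ the \emph{generic fiber} of $\Gamma$. The next lemma
is standard, see e.g.~\cite[\S1]{ACP}.

\begin{lem}\label{l:generic}
The maps $\Gamma_*$ depend only on the generic fiber of $\Gamma$. In
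particular, if $W=V$ and the generic fiber is the class of the generic
point of $V$, then they are the identity.
\end{lem}

\begin{proof}
If the generic fiber vanishes, then $\Gamma$ is supported on $D\times W$
for a proper closed subset $D\subset V$. Every zero-cycle on $V_L$ is
rationally equivalent to one disjoint from $D_L$, so $\Gamma_*=0$. For
the last statement compare $\Gamma$ with the diagonal.
\end{proof}

Let $\cO$ be the local ring of a smooth variety along a prime divisor,
with uniformizer $u$, fraction field $K$ and residue field $\kappa$. For
a smooth $\cO$-scheme $\mathcal V$ there is a specialization map
$\spz:\CH_*(\mathcal V_K)\to\CH_*(\mathcal V_\kappa)$. It is computed by
extending a class to $\mathcal V$ in any way and intersecting with the
divisor $u=0$ \cite[\S20.3]{Fu}.

\begin{lem}\label{l:special}
Let $\mathcal W\to\Aff^1_\cO=\Spec\cO[w]$ be smooth and projective, and
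suppose that $\mathcal W_\kappa\cong V\times\Aff^1_\kappa$ over
$\Aff^1_\kappa$. Then for every $\xi\in\CH_1(\mathcal W_K)$ we have
$$\spz(\xi|_{w=0})=\spz(\xi|_{w=1})\quad\text{in }\CH_0(V).$$
\end{lem}

\begin{proof}
Intersections with the divisors $u=0$ and $w=c$ commute, hence
$\spz(\xi|_{w=c})=\spz(\xi)|_{w=c}$ for $c=0,1$. Every class on
$V\times\Aff^1_\kappa$ is pulled back from $V$, so the right-hand side
does not depend on $c$.
\end{proof}

\section{The Seidel representation}\label{s:seidel}

Let $(F,\omega)$ be a closed connected symplectic manifold of real
dimension $2n$ with $[\omega]=c_1(F)$, and put $H=H(F)$. Hamiltonian
fibrations $P\to S^2$ with fiber $F$ are classified by elements
$\gamma\in\pi_1(\Ham(F,\omega))=\pi_2(B\Ham(F,\omega))$. Pulling back by a
map $S^2\to S^2$ of degree $j$ replaces $\gamma$ by $\gamma^j$.

Fix two distinct points $a,b\in S^2$, and identify the fibers over them
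with $F$ by trivializing $P$ along an arc from $a$ to $b$. Denote by
$c_1^v$ the first Chern class of the vertical tangent bundle. Let $J$ be
a generic almost complex structure compatible with the fibration, and
let $A\in H_2(P;\ZZ)$ be a class of sections. Since $F$ is monotone,
evaluation at $a$ and $b$ on the space of $J$-holomorphic sections in the
class $A$ is a pseudo-cycle in $F\times F$, of real dimension
$2n+2c_1^v(A)$ \cite[Chapter~8]{MS}. Only classes with $|c_1^v(A)|\le n$
can give a nonzero homology class. The area of $A$ is determined by
$c_1^v(A)$, so by Gromov compactness only finitely many $A$ contribute.
The sum of these pseudo-cycles, viewed as a correspondence, defines an
endomorphism $\Psi(\gamma)$ of the lattice $H$.

\begin{thm}[\cite{Se}, \cite{LMP}, {\cite[\S11.4]{MS}}]\label{t:seidel}
The operator $\Psi(\gamma)$ depends only on $\gamma$, and
$$\Psi(\gamma\gamma')=\Psi(\gamma)\Psi(\gamma'),\qquad\Psi(1)=\mathrm{id}.$$
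\end{thm}

In the usual formulation $\Psi(\gamma)$ is quantum multiplication by the
Seidel element of $\gamma$. We have set the Novikov variable equal to
$1$, which is possible because all the sums are finite.

\begin{lem}\label{l:ch}
For every $\gamma$ there are integers $n_1,\dots,n_m$, where $m=\rk H$,
such that $\sum_{j=1}^m n_j\Psi(\gamma^j)=\mathrm{id}$.
\end{lem}

\begin{proof}
The inverse $\Psi(\gamma^{-1})$ of $\Psi(\gamma)$ also preserves $H$. So
the characteristic polynomial of $\Psi(\gamma)$ has integer coefficients
and constant term $\pm1$. Now apply the Cayley--Hamilton theorem.
\end{proof}

\section{From Fano families to Hamiltonian fibrations}\label{s:fano-ham}

Let $L$ be a field of characteristic zero and $\pi:Y\to\PP^1_L$ a smooth
Fano family of relative dimension $n$. Let $z$ be the affine coordinate
on $\PP^1$, and fix $u\in L\setminus\{0\}$.

\subsection{Stable sections}
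For $d\in\ZZ$ let $\cM_d(Y)$ be the stack of genus zero stable maps
$f:(C,p_1,p_2)\to Y$ such that $\pi\circ f$ has degree $1$ and
$\deg f^*T_{Y/\PP^1}=d$. Exactly one component $C_0$ of $C$ is not mapped
into a fiber, and $f$ maps it isomorphically onto a section. We call
$C_0$ the \emph{root} of the tree $C$.

The divisor $-K_{Y/\PP^1}+lY_0$ is ample for $l\gg0$, and its degree on
$C$ is $d+l$. Hence $\cM_d(Y)$ is a proper Deligne--Mumford stack with
projective coarse moduli space $\rho:\cM_d(Y)\to M_d(Y)$~\cite{FP}. It
carries a virtual class of dimension $n+d+2$ \cite{Be,BF}. Put
$$v_d(Y)=\rho_*[\cM_d(Y)]^{\vir}\in\CH_{n+d+2}(M_d(Y))_\QQ.$$
The evaluation map factors through $\mathrm{ev}:M_d(Y)\to Y\times Y$.
Using the refined Gysin map of $\iota:Y_u\times Y_0\to Y\times Y$, define
\begin{equation}\label{eq:Z}
Z(Y)=\sum_{d=-n}^{n}\mathrm{ev}_*\,\iota^!\,v_d(Y)\in\CH_*(Y_u\times Y_0)_\QQ.
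\end{equation}
The term indexed by $d$ has dimension $n+d$.

Given $x\in Y_u(L)$, let $\iota_x:\{x\}\times Y_0\to Y\times Y$ be the
inclusion, and let $M_x(Y)\subset M_0(Y)$ be the preimage of
$\{x\}\times Y_0$. We obtain a zero-cycle class
\begin{equation}\label{eq:zx}
\zeta_x(Y)=\iota_x^!\,v_0(Y)\in\CH_0(M_x(Y))_\QQ.
\end{equation}
By functoriality of Gysin maps, $\deg\zeta_x(Y)$ is the degree of the
zero-dimensional part of $Z(Y)_*[x]$. All these constructions commute
with extension of the ground field.

\subsection{Base changes}
Consider the polynomials
\begin{equation}\label{eq:phi}
\varphi_1(z)=z,\qquad\varphi_j(z)=z+z^{j-1}(z-u)\quad(j\ge2).
\end{equation}
The map $\varphi_j:\PP^1\to\PP^1$ has degree $j$ and fixes $0$ and $u$.
Let $Y^{(j)}\to\PP^1$ be the pull-back of $Y$ by $\varphi_j$. It is again
a smooth Fano family, and its fibers over $u$ and $0$ are $Y_u$ and
$Y_0$.

\begin{prop}\label{p:identity}
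Suppose that $L\subset\CC$. There are integers $n_1,\dots,n_m$ such that
$\sum_j n_jZ(Y^{(j)})$ acts on rational cohomology as parallel transport
from $Y_{u,\CC}$ to $Y_{0,\CC}$.
\end{prop}

\begin{proof}
We may assume that $L=\CC$. Choose a K\"ahler form on $Y$ in the class of
$-K_{Y/\PP^1}+lY_0$. Its restriction $\omega$ to $F=Y_u$ represents
$c_1(F)$, and it makes $Y\to\PP^1$ a Hamiltonian fibration. Let $\gamma$
be the corresponding loop. Then $Y^{(j)}$ corresponds to $\gamma^j$.

We claim that $Z(Y^{(j)})$ acts as $\Psi(\gamma^j)$, once the cohomology
groups of the two fibers are identified by parallel transport. By the
projection formula, the pairing of $Z(Y^{(j)})$ with a product of two
cycles in $Y_u$ and $Y_0$ is the algebraic two-point Gromov--Witten
invariant of $Y^{(j)}$ with these constraints, summed over the classes of
sections. Algebraic and symplectic Gromov--Witten invariants of a
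projective manifold agree~\cite{LT,Si}. We compute the latter with a
generic $J$ compatible with the fibration and with generic cycles in the
two fibers. By the pseudo-cycle property recalled in~\S\ref{s:seidel},
the stable maps meeting the constraints are then finitely many regular
sections, without bubbles. So the invariant is their signed number,
which is the corresponding matrix entry of $\Psi(\gamma^j)$. This proves
the claim, and the proposition follows from Lemma~\ref{l:ch}.
\end{proof}

\begin{rem}
The base changes cannot be avoided. If $Y$ is the Hirzebruch surface
$F_1$, then every class of sections has odd vertical degree, and so
$\zeta_x(Y)=0$.
\end{rem}

\section{Proof of Theorem~\ref{mt:integral}}\label{s:integral}

We first prove an integrality criterion for virtual classes, and then
verify it for stable sections. Chow groups of stacks are taken with
rational coefficients, as in~\cite{Vi}. We call a rational Chow class on
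a scheme \emph{integral} if it comes from the integral Chow group.

\subsection{An integrality criterion}
Let $\cA$ be a smooth proper Deligne--Mumford stack of pure dimension
over $L$, with projective coarse space $A$. Let $\cM\subset\cA$ be a
closed substack with ideal $\cI$ and coarse space $\rho:\cM\to M$.
Suppose we are given a vector bundle $\cE$ on $\cM$ and a surjection
$\cE^\vee\to\cI/\cI^2$. This embeds the normal cone of $\cM$ in $\cE$.
Intersecting the cone with the zero section gives a class $[\cM]^{\vir}$
of dimension $\nu=\dim\cA-\rk\cE$.

\begin{prop}\label{p:criterion}
Assume that for every geometric point $y$ of $\cM$ and every nontrivial
subgroup $G\subset\Aut(y)$ we have
\begin{equation}\label{eq:star}
\dim(T_y\cA)^G-\dim\cE_y^G<\dim\cA-\rk\cE.
\end{equation}
Then $\rho_*[\cM]^{\vir}$ is integral.
\end{prop}

\begin{proof}
We use three facts about the map from a separated Deligne--Mumford stack
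in characteristic zero to its coarse space~\cite[\S\S2.2--2.3]{AV}. Its
formation commutes with flat base change. Push-forward along it is exact
and preserves coherence. \'Etale locally on the coarse space, near a
point $y$, the stack has the form $[U/\Aut(y)]$. Moreover, every coherent
sheaf on $\cA$ is a quotient of a vector bundle
\cite[Theorem~4.4 and Proposition~5.1]{Kr}. We fix a vector bundle
$\mathcal V$ on $\cA$ with a surjection onto $\cE$.

\subsubsection*{Step 1. Reduction to an affine coarse space.}
By Jouanolou's construction~\cite{Jo} there is an affine scheme
$A'=\Spec R$ which is a torsor under a vector bundle, of rank $a$ say,
over $A$. Pull back all the data to $A'$. The virtual class is replaced
by its flat pull-back. The map $\CH_\nu(M)\to\CH_{\nu+a}(M\times_AA')$ is
an isomorphism, and both sides of~\eqref{eq:star} increase by $a$. So it
is enough to treat the new data. We keep the notation $\cA,\cM,\cE,M$ for
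them, and put $\delta=\nu+a$.

Now the coarse space of $\cA$ is $\Spec R$. Global sections are exact on
quasi-coherent sheaves, hence vector bundles are projective objects. We
have $M=\Spec R/I$, where $I=H^0(\cI)$. We are free to replace $R$ by an
\'etale $R$-algebra $R'$ with $R'/IR'=R/I$, since this changes neither
$\cM$ nor its normal cone. In particular we can remove any closed subset
of $\cA$ which is disjoint from $\cM$, by inverting a suitable element of
$1+I$.

\subsubsection*{Step 2. Writing $\cM$ as a zero locus.}
The surjection $\mathcal V|_\cM\to\cE$ splits. So $\cE$ is the image of an
idempotent $e_0\in\End(\mathcal V|_\cM)$. Lift $e_0$ to an endomorphism $e$
of $\mathcal V$. The ring $R[e]\subset\End(\mathcal V)$ is commutative and
finite over $R$. Let $\mathfrak n$ be the kernel of
$R[e]\to\End(\mathcal V|_\cM)$. It contains $IR[e]$. Conversely, the
non-leading coefficients of the characteristic polynomial of an element
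of $\mathfrak n$ lie in $I$, so a power of this element lies in $IR[e]$.
Thus $\mathfrak n$ and $IR[e]$ have the same radical.

It follows that the idempotent $e_0\in R[e]/\mathfrak n$ lifts to an
idempotent after base change to the henselization of the pair $(R,I)$
\cite[Tag 09XI]{St}. It therefore lifts over some $R'$ as in Step~1.
After replacing $R$ by $R'$, the image of this lift is a vector bundle on
$\cA$ extending $\cE$. We denote it by $\cE$ as well, and discard the
components of $\cA$ that miss $\cM$.

By projectivity, $\cE^\vee\to\cI/\cI^2$ lifts to a map $\cE^\vee\to\cI$.
By Nakayama's lemma this map is surjective near $\cM$. After shrinking we
obtain a section $s$ of $\cE$ whose zero locus is $\cM$ and whose
localized top Chern class is $[\cM]^{\vir}$.

In a chart $[U/\Aut(y)]$, the fixed loci $U^G$ are smooth and the
left-hand side of~\eqref{eq:star} is locally constant on each of them.
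So~\eqref{eq:star} is an open condition on $y$. Shrinking once more, we
may assume that it holds at every point of $\cA$.

\subsubsection*{Step 3. General sections.}
Let $W\subset H^0(\cA,\cE)$ be a finite-dimensional $L$-subspace which
contains $s$ and generates $H^0(\cA,\cE)$ as an $R$-module. By exactness
of global sections, the values of $W$ at a geometric point $y$ span
$\cE_y^{\Aut(y)}$.

Stratify $\cA$ by finitely many irreducible, reduced, locally closed
substacks $\mathcal S$ over which the inertia is flat. On $\mathcal S$ the
spaces $\cE_y^{\Aut(y)}$ form a subbundle $\cE^{\mathrm{inv}}$, and the
sections in $W$ lie in it and generate it. Hence the locus
$\{(y,\sigma)\mid\sigma(y)=0\}\subset\mathcal S\times W$ is a subbundle of
corank $\rk\cE^{\mathrm{inv}}$. In a chart centered at $y\in\mathcal S$ the
stratum lies in the fixed locus of $\Aut(y)$. So a general $\sigma\in W$
vanishes on a subset of $\mathcal S$ of dimension at most
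$$\dim\mathcal S-\rk\cE^{\mathrm{inv}}\le
\dim(T_y\cA)^{\Aut(y)}-\dim\cE_y^{\Aut(y)}.$$
The right-hand side equals $\delta$ if $\Aut(y)$ is trivial.
By~\eqref{eq:star} it is smaller than $\delta$ otherwise.

We conclude that there is a dense open set $W^\circ\subset W$ with the
following property. For $\sigma\in W^\circ$ the zero locus of $\sigma$ has
dimension at most $\delta$, and its points with nontrivial stabilizer
form a subset of dimension less than $\delta$. As $L$ is infinite, we can
choose such a $\sigma$ defined over $L$.

\subsubsection*{Step 4. Specialization.}
Let $\mathcal Z\subset\cA\times\Aff^1$ be the zero locus of
$s_t=(1-t)s+t\sigma$, and let $\epsilon\in\CH_{\delta+1}(\mathcal Z)_\QQ$ be
its localized top Chern class. Then $[\cM]^{\vir}=0^!\epsilon$, where
$0^!$ is the Gysin map for $t=0$ \cite[Proposition~14.1]{Fu}.

The set $T=\{t\mid s_t\in W^\circ\}$ is open and dense in $\Aff^1$. Over
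$T$ the stack $\mathcal Z$ has the expected dimension $\delta+1$. So the
restriction of $\epsilon$ to $T$ is the fundamental cycle of
$\mathcal Z|_T$, which has integer coefficients. The points of
$\mathcal Z|_T$ with nontrivial stabilizer form a subset of dimension at
most $\delta$. Hence every component has trivial generic stabilizer.

Let $\epsilon'$ be the closure of this cycle in $\mathcal Z$. The
difference $\epsilon-\epsilon'$ is supported on finitely many fibers over
$\Aff^1$, and is therefore killed by $0^!$. Because the generic
stabilizers are trivial, the push-forward $\rho_*\epsilon'$ to the coarse
space of $\mathcal Z$ is a cycle with integer coefficients. The fiber of
that coarse space over $t=0$ is $M$, and proper push-forward commutes
with $0^!$. Thus $\rho_*[\cM]^{\vir}=0^!\rho_*\epsilon'$ is integral.
\end{proof}

\subsection{Automorphisms of stable sections}
Embed $Y$ in $\PP^N$ by a multiple of $-K_{Y/\PP^1}+lY_0$. Then
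$\cM=\cM_d(Y)$ is a closed substack of a stack $\cA$ of two-pointed genus
zero stable maps to $\PP^N$ of a fixed degree. The stack $\cA$ is smooth
and proper, with projective coarse space~\cite{FP}.

The normal bundle $\mathcal N$ of $Y$ in $\PP^N$ is globally generated, so
the spaces $H^0(C,f^*\mathcal N)$ form a vector bundle $\cE$ on $\cM$. The
normal bundle sequence makes $\cE$ an obstruction bundle for
$\cM\subset\cA$. The resulting class is the virtual class of $\cM$, by
functoriality of virtual pull-backs
\cite[Corollary~4.9 and \S5.1]{Ma}. Theorem~\ref{mt:integral} therefore
follows from Proposition~\ref{p:criterion} and the next lemma.

\begin{lem}\label{l:fixed}
Inequality~\eqref{eq:star} holds at every geometric point
$y=(C,p_1,p_2,f)$ of $\cM_d(Y)$.
\end{lem}

\begin{proof}
Let $\mathrm{def}$ and $\mathrm{aut}$ be the spaces of first order
deformations and of infinitesimal automorphisms of $(C,p_1,p_2)$. As
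virtual representations of $\Aut(y)$,
$$T_y\cA-\cE_y=\chi(C,f^*T_Y)+(\mathrm{def}-\mathrm{aut}).$$
The two summands have dimensions $n+1+\deg f^*T_Y$ and $-1$. Let
$G\subset\Aut(y)$ be nontrivial. We will show that passing to
$G$-invariants strictly lowers the first number and does not raise the
second. Note that $G$ fixes the root $C_0$ pointwise, since $f|_{C_0}$ is
injective.

\subsubsection*{The first summand.}
The map $f$ factors through $\bar f:C/G\to Y$, and $C/G$ is a connected
curve of arithmetic genus zero. So the invariant part of
$\chi(C,f^*T_Y)$ has dimension $n+1+\deg\bar f^*T_Y$. For a component $D$
of $C$ let $G_D\subset G$ be the subgroup fixing $D$ pointwise. Then
\begin{equation}\label{eq:drop}
\deg f^*T_Y-\deg\bar f^*T_Y=
\sum_D\Bigl(1-\frac{|G_D|}{|G|}\Bigr)\deg(f^*T_Y|_D).
\end{equation}
The root contributes $0$. Every other component maps into a Fano fiber.
Its degree is therefore nonnegative, and positive unless the component is
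contracted.

Suppose that~\eqref{eq:drop} vanishes. Then $G$ fixes every
non-contracted component pointwise. By stability, each end component of
the tree is either non-contracted or carries a marked point, so it is
preserved by $G$. Hence $G$ preserves all the components and fixes all
the nodes. A contracted component has at least three special points, so
it too is fixed pointwise. This contradicts $G\ne1$.
Thus~\eqref{eq:drop} is positive.

\subsubsection*{The second summand.}
Write $S_D$ for the set of nodes and marked points on $D$. For a node $q$
let $T_q',T_q''$ be the tangent lines to its two branches. We have
\begin{equation}\label{eq:def}
\mathrm{def}-\mathrm{aut}=\bigoplus_qT'_q\otimes T''_q-
\bigoplus_D\chi\bigl(D,T_D(-S_D)\bigr).
\end{equation}

The stabilizer of a component $D\ne C_0$ fixes the node by which $D$ is
attached in the direction of the root. It therefore acts on $D$ through a
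cyclic group. If this action is nontrivial, we say that $D$ is
\emph{rotated}. In that case there is exactly one more fixed point, which
we call the \emph{pole} of $D$. A pole is \emph{free} if it does not
belong to $S_D$. A node $q$ is \emph{obstructed} if its stabilizer acts
nontrivially on $T'_q\otimes T''_q$. (No element of $G$ interchanges the
branches of a node, because $G$ preserves the root.)

Let $c$, $\tau$ and $o$ be the numbers of $G$-orbits of components, free
poles and obstructed nodes. There are $c-1$ orbits of nodes, so the first
sum in~\eqref{eq:def} has invariant part of dimension $c-1-o$.

Invariant vector fields on $D$ vanishing on $S_D$ correspond to vector
fields on the quotient of $D$ vanishing on a set $\bar S_D$, which
consists of the image of $S_D$ and the branch points. So the orbit of $D$
contributes $3-|\bar S_D|$ to the invariant part of the second sum. The
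sum of $|\bar S_D|$ over all orbits is $2(c-1)+2+\tau$. Altogether
$$\dim(\mathrm{def}-\mathrm{aut})^G=(c-1-o)-3c+(2c+\tau)=-1+\tau-o.$$

It remains to see that $\tau\le o$. Start at a free pole, on a component
$D$. Let $q$ be the node joining $D$ to the next component $D'$ in the
direction of the root. The stabilizer of $q$ equals that of $D$, and it
acts nontrivially on $T_qD$. If $q$ is not obstructed, then this
stabilizer also acts nontrivially on $T_qD'$. In that case $D'\neq C_0$,
the component $D'$ is rotated, and $q$ is its pole. We then repeat the
argument with $D'$ in place of $D$. The process must stop, and it stops
at an obstructed node.

The free pole can be recovered from this node by moving away from the
root, always passing through the pole of the current component. We have
thus defined a $G$-equivariant injection from free poles to obstructed
nodes, and $\tau\le o$ follows.
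\end{proof}

\section{Proofs of Theorems~\ref{mt:ch0} and~\ref{mt:transport} and of
Corollary~\ref{mc:index}}\label{s:proofs}

Gysin maps and proper push-forwards are defined on integral Chow groups.
So Theorem~\ref{mt:integral} implies that the classes~\eqref{eq:Z}
and~\eqref{eq:zx} are integral, for every smooth Fano family.

\begin{proof}[Proof of Theorem~\ref{mt:transport}]
If $s=t$ take the diagonal. Otherwise choose the coordinate so that $t=0$
and $s=u\in k\setminus\{0\}$. The class $\sum n_jZ(X^{(j)})$ of
Proposition~\ref{p:identity} is integral and defined over $k$. Parallel
transport preserves degrees, so it is induced by the $n$-dimensional part
of this class.
\end{proof}

For Theorem~\ref{mt:ch0} we need the following consequence of the
integrality of~\eqref{eq:zx}.

\begin{prop}\label{p:curves}
Let $\pi:Y\to\PP^1_L$ be a smooth Fano family, let
$u\in L\setminus\{0\}$ and let $x\in Y_u(L)$. There are finitely many
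finite extensions $L_i/L$, integers $m_i$ and $j_i\geq1$, and morphisms
$\sigma_i:\PP^1_{L_i}\to Y_{L_i}$ such that:
\begin{enumerate}
\item $\sum_im_i[L_i:L]=1$;
\item $\pi\circ\sigma_i=\varphi_{j_i}$;
\item $\sigma_i(u)$ is rationally equivalent to $x$ in the fiber
$(Y_u)_{L_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
The data $Y,u,x$ are defined over a finitely generated subfield of $L$,
which we embed in $\CC$. Parallel transport takes the class of a point to
the class of a point. So Proposition~\ref{p:identity} gives
$$\sum_jn_j\deg\zeta_x(Y^{(j)})=1.$$
These degrees do not change under field extension. Each
$\zeta_x(Y^{(j)})$ is represented over $L$ by a zero-cycle with integer
coefficients. Hence there are closed points $y_i\in M_x(Y^{(j_i)})$, with
residue fields $L_i$, and integers $m_i$ satisfying~(1).

Fix $i$. The point $y_i$ gives a stable section $f:C\to Y^{(j_i)}$ over
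$\bar L$ with $f(p_1)=x$. Its isomorphism class is fixed by
$\mathrm{Gal}(\bar L/L_i)$. The map $f$ itself need not descend to $L_i$,
but anything determined by its isomorphism class does. In particular the
section $f(C_0)$ is defined over $L_i$. Composing it with
$Y^{(j_i)}\to Y$ we obtain $\sigma_i$ satisfying~(2).

If $p_1\in C_0$, then $\sigma_i(u)=x$. Otherwise let $C_0,C_1,\dots,C_e$
be the chain of components leading from the root to $p_1$. Put
$q_h=C_h\cap C_{h+1}$ for $h<e$, and $q_e=p_1$. The components
$C_1,\dots,C_e$ map to $Y_u$, and $f(q_0)=\sigma_i(u)$. Each $f(q_h)$ is an
$L_i$-point. If $C_h$ is contracted, then $f(q_{h-1})=f(q_h)$. If it is
not, then the curve $f(C_h)$ is defined over $L_i$, and so are the images
of $q_{h-1}$ and $q_h$ in its normalization. This normalization has genus
zero and a rational point, so it is $\PP^1_{L_i}$. In both cases
$f(q_{h-1})$ and $f(q_h)$ are rationally equivalent in $(Y_u)_{L_i}$.
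This proves~(3).
\end{proof}

We can now give the
\begin{proof}[Proof of Theorem~\ref{mt:ch0}]
Choose the coordinate so that $t=0$, and let $\jmath:X_0\to X$ be the
inclusion. Put $K=k(X)$ and $u=\pi^*z\in K$. The generic point of $X$ is
a $K$-point $x$ of $X_K$, lying in the fiber $X_u$ over $u\in\PP^1(K)$.
Apply Proposition~\ref{p:curves} to $X_K$, $u$ and $x$. Writing $N_i$ for
push-forward from $L_i$ to $K$, define
$$\Gamma_K=\sum_im_iN_i[\sigma_i(0)]\in\CH_0\bigl((X_0)_K\bigr).$$
Let $\Gamma\in\CH_{n+1}(X\times X_0)$ be a class with generic fiber
$\Gamma_K$. We will show that $\Gamma_*$ is inverse to $\jmath_*$ over
every extension of $k$.

\subsubsection*{Step 1. $\jmath_*\Gamma_*=\mathrm{id}$.}
The points $\sigma_i(0)$ and $\sigma_i(u)$ are rationally equivalent in
$X_{L_i}$. By properties (3) and (1),
$$\jmath_*\Gamma_K=\sum_im_i[L_i:K]\,[x]=[x].$$
So the correspondence $(\mathrm{id}\times\jmath)_*\Gamma$ has the generic
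point of $X$ as its generic fiber, and Lemma~\ref{l:generic} applies.

\subsubsection*{Step 2. $\Gamma_*\jmath_*=\mathrm{id}$.}
Let $\cO$ be the local ring of $X$ along $X_0$. It has uniformizer $u$,
fraction field $K$ and residue field $\kappa=k(X_0)$. The composition
$\Gamma_*\jmath_*$ is induced by the restriction of $\Gamma$ to
$X_0\times X_0$. The generic fiber of this restriction is
$\spz(\Gamma_K)\in\CH_0((X_0)_\kappa)$. By Lemma~\ref{l:generic} it is
enough to show that $\spz(\Gamma_K)=[x_0]$, where $x_0$ is the generic
point of $X_0$.

Fix $i$. Let $\mathcal W\to\Aff^1_\cO$ be the pull-back of $X$ by the map
$w\mapsto\varphi_{j_i}(uw)$. By~\eqref{eq:phi} this map is defined over
$\cO$ and vanishes identically modulo $u$. Hence
$\mathcal W_\kappa=(X_0)_\kappa\times\Aff^1_\kappa$. The slice $w=0$ of
$\mathcal W$ is the constant family $X_0\times\Spec\cO$. The slice $w=1$ is
$X\times_{\PP^1}\Spec\cO$, whose generic fiber is $X_u$. The latter has a
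tautological section, which shows that $\spz[x]=[x_0]$.

By property (2), the map $w\mapsto\sigma_i(uw)$ is a section of
$\mathcal W$ over $\Aff^1_{L_i}$. Push it forward to a $1$-cycle on
$\mathcal W_K$, and apply Lemma~\ref{l:special} and then property~(3). We
get
$$\spz N_i[\sigma_i(0)]=\spz N_i[\sigma_i(u)]
=[L_i:K]\spz[x]=[L_i:K]\,[x_0].$$
Multiplying by $m_i$ and summing gives $\spz(\Gamma_K)=[x_0]$, as
required.

The remaining statements of the theorem follow because $\jmath_*$
preserves degrees.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc:index}]
Put $L=k(B)$. Let $\eta\in B(L)$ be the generic point, and choose
$b\in B(k)$. The variety $(X_b)_L$ has a rational point, so its index is
$1$. By Theorem~\ref{mt:ch0}, the fibers over two $L$-points lying in the
image of $\PP^1(L)$ under a morphism $\PP^1_L\to B_L$ have the same index.
So it suffices to join $b$ to $\eta$ by a chain of such morphisms, that
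is, to show that these points are $R$-equivalent.

If $B$ is smooth, projective and stably rational, then all its $L$-points
are $R$-equivalent. Indeed, the set of $R$-equivalence classes is
compatible with products, and it is a birational invariant of smooth
projective varieties~\cite[\S4]{CTS}.

Suppose now that $B=\PP^r\setminus\Delta$ with
$\operatorname{codim}\Delta\ge2$. The lines joining $b$ to $\Delta$ sweep
out a proper closed subset of $\PP^r$. It is defined over $k$, so it does
not contain $\eta$. The line through $b$ and $\eta$ therefore lies in
$B_L$.
\end{proof}

\section{Discussion and questions}\label{s:discussion}

\subsection{Rational points and birational type}
Theorem~\ref{mt:ch0} shows that the fibers of a smooth Fano family over
$\PP^1$ cannot be distinguished by their Chow groups of zero-cycles. Are
they stably birational? A positive answer would settle questions (1) and
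(2) of~\S\ref{s:intro} for Fano fibers.

It is so for pencils of hyperplane sections. Let $V\subset\PP^N$ be smooth
of codimension $c$, with dual variety $V^*$ of codimension $e+1\ge2$. By
biduality, the projectivized conormal bundle of $V$ is generically a
bundle of linear spaces $\PP^e$ over $V^*$. Restricting to a smooth
connected hyperplane section $\Sigma$, we see that
$\Sigma\times\PP^{c-1}$ is birational to $V^*\times\PP^{e-1}$, whichever
$\Sigma$ we choose. We know of no substitute for this argument in a
general family.

\subsection{Fibers which are not Fano}
We used the Fano condition twice: to make $\Psi$ an automorphism of an
integral lattice, and in~\eqref{eq:drop}. For arbitrary fibers an integral
version of the Seidel map is available on the symplectic side~\cite{BPX}.
If the counts defining it were shown to come from integral algebraic
cycles over the ground field, we would expect Theorem~\ref{mt:ch0} to
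extend to all smooth projective families over $\PP^1$.

\subsection{Cycles of positive dimension}
Theorem~\ref{mt:transport} identifies the fibers only up to homological
equivalence. Can the correspondence be chosen to be invertible modulo
rational equivalence? For zero-cycles this was possible because the two
marked points become rationally equivalent when their fibers come
together. For cycles of positive dimension one would need the Seidel
element to be invertible in the quantum Chow ring.

\end{document}
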